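\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremIntro}{Theorem}
\theoremstyle{remark}
\newtheorem*{exampleIntro}{Example}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\zz}{\mathfrak{z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Hilb}[1]{\mathbf{Hilb}^n_{#1}}
\newcommand{\St}{\mathbf{St}}
\DeclareMathOperator{\In}{in}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{The number of irreducible components of the Hilbert scheme}
\author{Claude}
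\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $n\geq4$ and work in characteristic zero. We prove that the Hilbert scheme of subschemes of $\PP^n$ with Hilbert polynomial $p(t)$ has $\exp(a^{2-2/n+o(1)})$ irreducible components, where $a$ is the number of constant summands in the Gotzmann decomposition of $p(t)$. The estimate is uniform over all Hilbert polynomials, whatever their degree and their other coefficients. For the Hilbert scheme of $d$ points, the logarithm of the number of components has exact order $d^{2-2/n}$. In particular, the components can be far more numerous than the Borel-fixed points.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Hilb{p(t)}$ be the Hilbert scheme of subschemes of $\PP^n$ with Hilbert polynomial $p(t)$. Only a few theorems apply to all these schemes. They are connected \cite{Ha}, their radius is bounded \cite{Re}, their lexicographic point is smooth \cite{RS}, and we know which of them are smooth \cite{SS}. None of these results says how large the number $N(p)$ of irreducible components is. This is the first of the open questions with which Kambe and Lella begin \cite{KL}.

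The known estimates are far apart. Iarrobino showed that Hilbert schemes of $d$ points are reducible for $n\geq3$ and $d\gg0$ \cite{Ia1}. He then gave a lower bound for the number of their components \cite{Ia2}, quoted in \cite{Si} as exponential in $d$. Ellia, Hirschowitz and Mezzetti proved superpolynomial growth for smooth space curves \cite{EHM}. For arbitrary $p(t)$, Bertone, Cioffi and Roggero \cite{BCR} obtain lower bounds by finding Borel-fixed points on different components, and Kambe and Lella optimize these bounds by means of a polyhedral fan. From above, Kweon \cite{Kw} gives $\log N(p)=O(r^{2n}\log r)$, where $r$ is the Gotzmann number.

We show that a single integer governs $N(p)$. The \emph{defect} $a$ of $p(t)$ is the number of constant summands in its Gotzmann decomposition. Equivalently, it is the largest number of isolated points of a subscheme with Hilbert polynomial $p(t)$.

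\begin{exampleIntro}
For $d$ points, $a=d$. For curves of degree $d$ and arithmetic genus $g$, one has $a=\binom{d-1}{2}-g$. The polynomial $6t-3$ studied in \cite{KL} has $a=6$. In $\PP^3$ it has $31$ Borel-fixed points, and three components are detected. Small cases like this one suggest that Borel-fixed points are more plentiful than components.
\end{exampleIntro}

We address two questions.
\begin{enumerate}
\item[\it (Q1)] How does $N(p)$ depend on $p(t)$?
\item[\it (Q2)] Are there enough Borel-fixed points to account for the components?
\end{enumerate}

\begin{theoremIntro}[Theorems \ref{thm:upper} and \ref{thm:lower}]
For each $n\geq4$ there are constants $c,C>0$ such that, for every Hilbert polynomial $p(t)$ of a subscheme of $\PP^n$,
\[
c\,a^{2-2/n}-C\ \leq\ \log N(p)\ \leq\ C\,a^{2-2/n}\log(a+1).
\]
\end{theoremIntro}

For instance, the Hilbert scheme containing the smooth rational curves of degree $d$ in $\PP^4$ has $\exp(d^{3+o(1)})$ components. For points, the logarithmic factor can be removed.

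\begin{theoremIntro}[Theorem \ref{thm:points}]
For each $n\geq4$ there are $c,C>0$ such that $c\,d^{2-2/n}\leq\log N(d)\leq C\,d^{2-2/n}$ for all large $d$.
\end{theoremIntro}

The scheme $\Hilb{d}$ has at most $\exp(d^{1-1/n+o(1)})$ Borel-fixed points, so the answer to \textit{(Q2)} is negative (Corollary \ref{cor:borel}). We leave two points open. We do not know whether the logarithm is needed for nonconstant $p(t)$. We also do not obtain the lower bound for $n=3$; see \cite{Je3} for the difficulties of that case.

The upper bound comes from B\'ezout's theorem on Gr\"obner strata \cite{LR}. The obstacle is that neither the dimension of a stratum nor the degree of its equations is bounded in terms of $a$. We trace both to a few long strings of standard monomials. Each string is forced by a hypersurface in a linear subspace, and this hypersurface can be varied and shortened. The argument refines Green's crystallization principle \cite{Gr}. For points, the exponent $2-2/n$ already occurs in the dimension estimate of Brian\c{c}on and Iarrobino \cite{BI}.

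For the lower bound, we exhibit a fixed system of matrix equations with $2^{m^2}$ rigid solutions of size $m$. We encode these solutions in subschemes of length $O(m^{n/(n-1)})$. We borrow the von Staudt constructions that underlie the universality theorems of Mn\"ev and Vakil \cite{Mn,Va}, and the method of trivial negative tangents of Iarrobino--Emsalem and Jelisiejew \cite{IE,Je1,Je2}. We apply the latter to a module on a complete intersection curve through the subscheme, instead of the subscheme itself. This keeps both the length and the number of variables small.

\medskip
\paragraph{\bf Organization} Section \ref{sec:prel} fixes notation. Section \ref{sec:borel} estimates the invariants of a strongly stable ideal in terms of the defect. Section \ref{sec:long} proves the upper bound. Section \ref{sec:rigid} constructs the modules needed for the lower bound. Section \ref{sec:appl} deduces that bound and treats Hilbert schemes of points.

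\section{Preliminaries}\label{sec:prel}

The field $\kk$ is algebraically closed of characteristic $0$, and $n\geq4$. Constants implied by $O(\cdot)$ and $\lesssim$ depend only on $n$. Until the end of Section \ref{sec:long}, $S=\kk[x_0,\dots,x_n]$ carries the reverse lexicographic order with $x_0<\dots<x_n$, and the dimension of a graded module means the dimension of its support in $\PP^n$.

Put $[j,s]=\binom{t-s+j}{j}$, and call $s$ its \emph{shift}. The Hilbert polynomial of a subscheme other than $\PP^n$ has a unique Gotzmann decomposition \cite{Go}
\begin{equation}\label{eq:gotz}
p(t)=\sum_{j=0}^{n-1}\ \sum_{r_{j+1}\leq s<r_j}[j,s],\qquad 0=r_n\leq\dots\leq r_0=r.
\end{equation}
We set $a_j=r_j-r_{j+1}$. The defect is $a=a_0$.

For a monomial $v$, let $|v|$ be its degree and $\min v$ the least index of a variable dividing it, with $\min 1=n$. Let $J$ be strongly stable, with set of minimal generators $G(J)$. We use the following facts from \cite{EK}. A monomial $v\in J$ lies in $G(J)$ if and only if $v/x_{\min v}\notin J$, and
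\[
J=\bigoplus_{v\in G(J)}v\,\kk[x_0,\dots,x_{\min v}].
\]
A generator $v$ contributes $\binom{n-\min v}{q}$ dimensions to $\Tor_q(J,\kk)$, in degree $|v|+q$.

We write $J_j=J:x_j^\infty$. This ideal is generated by monomials in $x_{j+1},\dots,x_n$. Where confusion could arise, the graded piece of $J$ of degree $s$ is written $(J)_s$. In generic coordinates initial ideals are strongly stable. Taking initial ideals commutes with setting the smallest variable to zero and with saturating by it \cite[Chapter 15]{Ei}.

For an ideal $I$, let $I^{(j)}/I$ be the largest submodule of $S/I$ of dimension less than $j$. If $J=\In(I)$ is strongly stable, then $S/J_j$ is free over $\kk[x_0,\dots,x_j]$, so
\begin{equation}\label{eq:filt}
\In(I^{(j)})\subseteq J_j.
\end{equation}

Put $T(J)=\dim\Hom(J,S/J)_0$.

\begin{lemma}[{cf.\ \cite{LR}}]\label{lem:stratum}
Let $J$ be strongly stable and generated in degrees at most $r$. The homogeneous ideals with initial ideal $J$ are parametrized by a closed subset $\St_J$ of an affine space of dimension at most $T(J)$. The equations of $\St_J$ and the coefficients of the reduced Gr\"obner basis are polynomials of degree $(r+1)^{O(1)}$.
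\end{lemma}

\begin{proof}
In degrees at most $r+1$, the term order is represented by integer weights of size $(r+1)^{O(1)}$. They give positive weights to the coefficients of a Gr\"obner basis. Buchberger's equations are homogeneous, of weight $(r+1)^{O(1)}$. Eliminating the variables that occur linearly embeds $\St_J$ in its tangent space at $J$ and preserves weights.
\end{proof}

We use B\'ezout's theorem in two forms \cite[Example 12.3.1]{Fu}. The number of components of an affine algebraic set is at most the product of the degrees of its equations. Also, a set defined by equations of degree at most $\Delta$ has at most $\Delta^c$ components of codimension $c$, as one sees by taking $c$ general combinations of the equations.

\section{Strongly stable ideals and the defect}\label{sec:borel}

Let $J$ be a saturated strongly stable ideal with Hilbert polynomial $p(t)$. A \emph{$j$-cell} is a monomial $\alpha\in\kk[x_{j+1},\dots,x_n]$ that lies in $J_{j+1}$ but not in $J_j$. The module $J_{j+1}/J_j$ has a finite filtration with quotients $\alpha\,\kk[x_0,\dots,x_j]$, one for each $j$-cell. Hence $p(t)$ is the sum of the polynomials $[j,|\alpha|]$ over all cells.

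For a monomial $u\in J_{j+1}\cap\kk[x_{j+2},\dots,x_n]$, let $\ell(u)$ be the least $\ell$ with $ux_{j+1}^\ell\in J_j$. The cells $ux_{j+1}^i$ with $i<\ell(u)$ form the \emph{$j$-column} on $u$. By strong stability, the maximum of $|u|+\ell(u)$ over nonempty $j$-columns is attained on $G(J_{j+1})$. Let $u_j$ be the lexicographically least generator attaining it. We call its column \emph{main} and put $\ell_j=\ell(u_j)$. If there are no $j$-cells, we set $\ell_j=0$ and $|u_j|=r_{j+1}$.

We pass from the cells to \eqref{eq:gotz} by descending induction on $j$, using
\[
[j,s]=[j,s+1]+[j-1,s].
\]
For $j\geq1$ this identity also holds for the corresponding Hilbert functions. Suppose that the dimensions greater than $j$ are done, and that they have created $\sigma_{j+1}$ summands $[j,s]$, all with $s<r_{j+1}$. Here $\sigma_n=0$. All cells of dimension greater than $j$ have degree less than $r_{j+1}$, so $J_{j+1}$ is $r_{j+1}$-regular and $|u_j|\leq r_{j+1}$.

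The created summands and the $j$-cells are the \emph{$j$-terms}. They all have shift less than $r_{j+1}+\ell_j$. List first the main column and then the other terms, each group by increasing shift, and move them to the shifts $r_{j+1},r_{j+1}+1,\dots$. No shift decreases. For $j\geq 1$, the total displacement $\sigma_j$ is the number of $(j-1)$-terms created. By the uniqueness of \eqref{eq:gotz}, there are $a_j$ terms of dimension $j$. Put $E_j=a_j-\ell_j$. Then $\sigma_{j+1}\leq E_j$, and in particular $\sigma_1\leq a$.

\begin{lemma}\label{lem:num}
Let $1\leq j<n$.
\begin{enumerate}[(i)]
\item Every $j$-cell outside the main column has degree at most $r_{j+1}+E_j$.
\item The sum of $\max(0,r_{j+1}-s)$ over the $j$-terms $[j,s]$ is at most $\sigma_j$.
\item $E_ja_j\leq3\sigma_j$ and $\ell_j(r_{j+1}-|u_j|)\leq\sigma_j$. If $\sigma_j>0$, then $a_j\leq3\sigma_j$.
\item $\sigma_j\lesssim a^{1/2^{j-1}}$ and $E_j\lesssim a^{1/2^j}$.
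\item In each degree less than $r_{j+1}+\ell_j$, the cells of dimension at most $j$ outside the main $j$-column contribute at most $a$ to the Hilbert function of $S/J$.
\end{enumerate}
\end{lemma}

\begin{proof}
If a cell $\alpha$ of degree greater than $r_{j+1}+1$ is not in the main column, then $\alpha/x_{\min\alpha}$ is again a cell outside it. So the $i$-th term outside the main column has shift at most $r_{j+1}+i$. This proves (i), and shows that this term moves by at least $\ell_j-1$. It also moves by at least $i$. Thus $\sigma_j\geq E_j(\ell_j-1)$ and $2\sigma_j\geq E_j(E_j+1)$, and adding gives $3\sigma_j\geq E_ja_j$. Each cell of the main column moves by $r_{j+1}-|u_j|$. This proves (iii), and (ii) is clear.

Part (iv) follows from $\sigma_{j+1}^2\leq E_j^2\leq3\sigma_j$. The cells in (v) are rewritten into terms of positive dimension with shift at least $r_{j+1}+\ell_j$, together with at most $a$ terms of dimension $0$.
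\end{proof}

Let $\kappa$ be the least $j\geq1$ with $\sigma_{j+1}=0$ and $|u_j|=r_{j+1}$. Then $\sigma_j>0$ for $1\leq j<\kappa$, and $\sigma_j=E_j=0$ for $j>\kappa$. By descending induction, for $j\geq\kappa$ the ideal $J_{j+1}$ is lexicographic, and a nonempty main $j$-column lies on
\begin{equation}\label{eq:lex}
u_j=x_n^{a_{n-1}}\cdots x_{j+2}^{a_{j+1}}.
\end{equation}
Indeed, every generator of $J_{j+1}$ of degree $r_{j+1}$ dominates this monomial in the Borel order. If $a=0$, then $J$ is lexicographic, so $N(p)=1$ by \cite{RS}; this case is known \cite{Sta}. From now on $a\geq1$.

\begin{lemma}\label{lem:gens}
We have $|G(J_j)|\lesssim1+E_j$ for $j\geq1$. Moreover
\[
|G(J)|\lesssim a^{1-1/n},\qquad \dim\Hom(J,J_1/J)_0\lesssim a^{2-2/n}.
\]
\end{lemma}

\begin{proof}
If $v\in G(J_j)\setminus G(J_{j+1})$, then $v/x_{\min v}$ is a $j$-cell, and it is in the main column for at most $n+1$ such $v$. As $E_{j+1}\lesssim E_j$, the first claim follows.

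Put $\tau=\lceil a^{1/n}\rceil$ and $\Gamma(J')=\sum_{v\in G(J')}\tau^{\min v-1}$. Let $J'\subseteq J''$ be strongly stable ideals of $\kk[x_{j+1},\dots,x_n]$. Suppose that $J''\setminus J'$ has at most $E$ monomials outside one set $\{ux_{j+1}^i\}_{i\geq0}$. We claim that
\begin{equation}\label{eq:gamma}
\Gamma(J')\lesssim\Gamma(J'')+\tau^{n-1}+E\tau^{j-1}.
\end{equation}
Fix $k$. A generator $v\in G(J')$ with $\min v=k$ is determined by its exponents of $x_{k+1},\dots,x_n$. Write $v=wm$ with $w\in G(J'')$ and $m\in\kk[x_k,\dots,x_{\min w}]$. For each $w$ there are $O(\tau^{\min w-k})$ generators with $|m|\leq n\tau$. They account for the first term.

If $|m|>n\tau$, some $x_i^\tau$ divides $m/x_k$. The monomials $vm'/(x_kx_i^\tau)$, with $m'\in\kk[x_{j+1},\dots,x_k]$ of degree at most $\tau$, lie in $J''\setminus J'$. There are $\gtrsim\tau^{k-j}$ of them, and each determines $v$ once $i$ and $k$ are given. They meet the exceptional set for at most $n^2$ generators $v$. This proves \eqref{eq:gamma}.

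Since $E_j\lesssim a^{1/2^j}\leq\tau^{n-j}$, applying \eqref{eq:gamma} to $J_j\subseteq J_{j+1}$ gives $\Gamma(J_j)\lesssim\tau^{n-1}$ for all $j$. In particular $|G(J)|\lesssim\tau^{n-1}$. Each nonempty $0$-column gives a generator $ux_1^{\ell(u)}$ of $J$, so there are $O(\tau^{n-1})$ such columns. Let $J^{[L]}\subseteq\kk[x_2,\dots,x_n]$ be spanned by the $u$ with $ux_1^L\in J$. Applying \eqref{eq:gamma} to $J^{[L]}\subseteq J_1$ gives $|G(J^{[L]})|\lesssim\tau^{n-2}$.

Now set $x_0=1$, and let $\varphi\colon J\to J_1/J$ be a nonzero homomorphism of multidegree $\delta\in\ZZ^n$. Consider the monomials $ux_1^L$ with nonzero image $u'x_1^{L'}$, up to a scalar.
\begin{itemize}
\item If $\delta_1\geq0$, take $|u|$ minimal and then $L$ maximal. Then $u\in G(J^{[L]})$ and $L\leq L'=\ell(u')-1$. So $u'x_1^L$ is a $0$-cell.
\item If $\delta_1<0$, take $|u|$ maximal and then $L$ minimal. Then $x_2u'\in G(J^{[L']})$ and $L'<L=\ell(u)$. So $ux_1^{L'}$ is a $0$-cell.
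\end{itemize}
In both cases the source and the target are determined by a $0$-cell and a generator of the corresponding ideal $J^{[\cdot]}$. A homomorphism is therefore determined by $O(a\tau^{n-2})$ of its coefficients.
\end{proof}

Put $\Phi_k(J)=\sum_{j\geq k}\binom{\ell_j+j+1}{j+1}$.

\begin{proposition}\label{prop:tangent}
Let $b=\sqrt a$ if $\kappa=1$, and $b=\sqrt a+\ell_1$ otherwise. Then
\[
T(J)\leq\Phi_\kappa(J)+O(a^{2-2/n}+b^3).
\]
\end{proposition}

\begin{proof}
Let $\Lambda\supseteq J$ be the lexicographic ideal whose cells are the main columns of dimension at least $\kappa$. Call the remaining cells of $J$ \emph{small}. We have
\[
T(J)\leq T(\Lambda)+\dim\Ext^1(\Lambda/J,S/\Lambda)_0+\dim\Hom(J,\Lambda/J)_0.
\]
The lexicographic point is smooth. Its component is parametrized by a flag of linear spaces and, for each $j\geq\kappa$, a form of degree $\ell_j$ on a $\PP^{j+1}$ \cite{RS}. Hence $T(\Lambda)\leq\Phi_\kappa(J)+O(1)$.

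Put $w_\kappa=E_\kappa$, and $w_j=a_j$ for $1\leq j<\kappa$. There are at most $w_j$ small $j$-cells, and none for $j>\kappa$. Lemmas \ref{lem:num} and \ref{lem:gens} give
\[
w_j^{j+1}\lesssim b^3,\qquad |G(J_j)|\,w_j\lesssim\sigma_j,\qquad w_{j+1}\lesssim w_j,\qquad w_1\lesssim b.
\]

\emph{The Ext term.} Let $\alpha$ be a small $j$-cell. The generators of $\Lambda$ do not involve $x_0,\dots,x_j$. By the self-duality of the Koszul complex and \cite{EK}, $\Ext^1(\alpha\,\kk[x_0,\dots,x_j],S/\Lambda)$ is free of bounded rank over $\kk[x_0,\dots,x_j]$. Its generators have degrees $|v|-2-|\alpha|$, with $v\in G(\Lambda)$ and $\min v\leq j+2$. Such a $v$ has degree at least $r_{\kappa+1}$ if $j=\kappa$, and degree $r_\kappa-E_\kappa$ if $j<\kappa$. So $|\alpha|-|v|\lesssim w_j$ when $j\geq1$. The Ext term is thus $O(a+\sum w_j^{j+1})=O(b^3)$.

\emph{The Hom term.} The $0$-cells are covered by Lemma \ref{lem:gens}. Let $\alpha$ be a small $j$-cell with $j\geq1$. Write $J=\bigoplus u\,J_u$, where $u$ runs over the monomials of $J_j$ in $x_{j+1},\dots,x_n$. Here $J_u$ is a nonzero ideal of $\kk[x_0,\dots,x_j]$. Its greatest common divisor is $x_j^{\ell(u)}$, where $\ell(u)$ refers to the $(j-1)$-column. A homomorphism from $J$ to $\alpha\,\kk[x_0,\dots,x_j]$ vanishes on $uJ_u$ unless $u\in G(J_j)$. Hence $\alpha$ contributes at most
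\[
\sum_{u\in G(J_j)}\dim\kk[x_0,\dots,x_j]_{|u|+\ell(u)-|\alpha|}.
\]
For $j=1$ we have $\sum_u\ell(u)\leq a$, $|u|\leq r_1$ and $\sum_\alpha(r_1-|\alpha|)\leq\sigma_1+w_1a_1\lesssim b^2$. So the total is $O(b^3)$.

For $j\geq2$ we have $|\alpha|\geq r_j-4\sigma_j$ and $|u|+\ell(u)\leq r_j+\ell_{j-1}$. So the total is $O(\sigma_j(\sigma_j+\ell_{j-1})^j)$. This is $O(b^3)$ for $j=2$. For $j\geq3$ it is $\lesssim(E_{j-1}a_{j-1})^j\lesssim\sigma_{j-1}^j\lesssim a^{3/2}$.
\end{proof}

\section{Long columns}\label{sec:long}

Fix constants $C_1\gg C_0\gg1$ depending only on $n$. For $j\geq1$, call the main $j$-column \emph{long} if $\ell_j>C_0a^{1/(j+1)}$. We first show that a long column of a generic initial ideal comes from the geometry of the subscheme.

\begin{lemma}\label{lem:structure}
Let $I$ be a saturated ideal in generic coordinates, and suppose that the main $j$-column of $J=\In(I)$ is long. Put $u=u_j$ and $D=|u|+\ell_j$. Let $J^\flat$ be generated by the elements of $J_j$ of degree less than $D$. Then there are a saturated ideal $K\subset I$ and a linear space $H$ of dimension $j+1$, with coordinate ring $S_H=S/I_H$, such that:
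\begin{enumerate}[(i)]
\item $I/K\cong\zz(-D)$ for an ideal $\zz\subseteq S_H$ without common factor, and $\In(K)\subseteq J^\flat$;
\item $u\notin\In(K^{(j+1)})$ and $\dim(K^{(j+1)}/K)_{D+1}\lesssim a$;
\item if $j\geq\kappa$, then $I^{(j+1)}$ contains a form $F$ with $\In(F)=u$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma \ref{lem:num}, $E_j$ and $r_{j+1}-|u|$ are $O(a^{1/(j+1)})$. So all generators of $J_j$ other than $v=ux_{j+1}^{\ell_j}$ have degree less than $D-\ell_j/2$. They generate $J^\flat$, and $J_j/J^\flat=v\,\kk[x_0,\dots,x_{j+1}]$.

Let $\bar I$ be the saturation of the image of $I$ in $\bar S=S/(x_0,\dots,x_{j-1})$. Its initial ideal is $J_j\bar S$. The syzygies of $J^\flat$ have degree less than $D$. By Buchberger's criterion, the ideal $B$ generated by $\bar I_{<D}$ therefore has initial ideal $J^\flat\bar S$. The module $\bar I/B$ is cyclic with Hilbert function $1,2,3,\dots$, so it is the coordinate ring of a line, generated in degree $D$.

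Let $I^-$ be generated by $I_{<D}$. It maps into $B$ and $\In(I^-)$ is strongly stable, so $\In(I^-)\subseteq J^\flat$. Conversely, let $w\in G(J^\flat)$. Then $wx_{j+1}^{D-1-|w|}\in J$, since otherwise all monomials of $w\,\kk[x_0,\dots,x_{j+1}]$ of degree $D-1$ would lie outside $J$, contradicting Lemma \ref{lem:num}(v). So $J^\flat/\In(I^-)$ has dimension at most $j$.

Consequently $I/I^-$ has dimension $j+1$ and multiplicity one. Put $K=I\cap(I^-)^{(j+1)}$. Then $I/K$ is torsion-free of rank one on a linear space $H$, say $I/K\cong\zz(-D')$. The image of $K$ in $\bar I/B$ has dimension at most $0$, so it is zero. As before, $\In(K)\subseteq J^\flat$. We also get a surjection $\OO(-D')\to\OO(-D)$ on a general line of $H$, so $D'=D$.

(ii) By \eqref{eq:filt}, $\In(K^{(j+1)})\subseteq J^\flat_{j+1}$. This ideal is $J_{j+1}$ with $u\,\kk[x_0,\dots,x_{j+1}]$ removed, and it is generated in degrees less than $D$. As $K$ and $I$ agree in degree $D-1$, Lemma \ref{lem:num}(v) bounds $J^\flat_{j+1}/\In(K)$ by $a$ in that degree. Hence it is $O(a)$ in degree $D+1$.

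(iii) For $i>j$, the module $I^{(i+1)}/I^{(i)}$ is finite and torsion-free over $\kk[x_0,\dots,x_i]$. By \eqref{eq:filt} its rank is at most $a_i$. Multiplying the characteristic polynomial of $x_{i+1}$ by a power of $x_{i+1}$, we get a form with initial term $x_{i+1}^{a_i}$ that kills this module. Let $F$ be the product of these forms, and use \eqref{eq:lex}.
\end{proof}

In this situation write $I^+=I^{(j+1)}$ and $K^+=K^{(j+1)}$. The module $I^+/K^+$ contains $I/K$ with quotient of dimension at most $j$. So it is also torsion-free of rank one on $H$.

Call $j\geq1$ \emph{large} if $a_j\geq C_1a$. Then $\sigma_j=0$ for every $J$, so $j\geq\kappa$ and the main $j$-column is long. Put $s_j=r_{j+1}+a+1$. A \emph{layer} of $\Hilb{p(t)}$ is the locally closed set on which $\dim I_{s_j}$ has a prescribed value for every large $j$. Let $N^*(p)\geq N(p)$ be the total number of components of all layers.

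\begin{lemma}\label{lem:moves}
Let $W$ be a component of a layer, let $J$ be the initial ideal of its general member, and let $k\geq\kappa$. For general $I\in W$, the ideals $I^{(k)}$ form a family of dimension at least $\Phi_k(J)-O(a)$.
\end{lemma}

\begin{proof}
It suffices to show, for each $j\geq\kappa$, that the general fibre of $I^{(j)}\mapsto I^{(j+1)}$ has dimension at least $\binom{\ell_j+j+1}{j+1}-O(a)$. We may assume that the main $j$-column is long.

We have $I_HF\subseteq K^+$. By Lemma \ref{lem:structure}(ii), the forms $G\in F\,\kk[x_0,\dots,x_{j+1}]_{\ell_j}$ with $I_HG\subseteq K$ form a subspace $\mathcal G$ of codimension $O(a)$. Let $\pi$ embed $I^+/K^+$ in a twist of $S_H$. It is injective on $\mathcal G$, because $F\notin K^+$. Let $\iota\colon\zz(-D)\to I^+/K$ be the inclusion. Then $\pi\iota$ is multiplication by a form $F_0$.

For $G\in\mathcal G$, define $I_G$ by letting $I_G/K$ be the image of $z\mapsto\iota(z)+Gz$. For $G$ near $0$, these ideals are saturated and have the Hilbert function of $I$, so they lie in $W$. Moreover $I_G^{(j+1)}=I^+$. Finally, $I_G^{(j)}$ determines $F_0+\pi(G)$ up to a scalar, as the greatest common divisor of its image under $\pi$.
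\end{proof}

The next lemma shortens the very long columns.

\begin{lemma}\label{lem:stable}
Let $j\geq1$ and $a_j\geq C_1a+1$. Let $p'$ be obtained by lowering $a_j$ by one and keeping the other $a_i$. Then $N^*(p)\leq N^*(p')$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:structure} to an ideal with Hilbert polynomial $p$ or $p'$. Here $J^\flat$ is generated by monomials in $x_{j+2},\dots,x_n$ of degree at most $r_{j+1}+1$. By Lemma \ref{lem:num}(ii), cells of dimension $0<i<j$ have degree at least $r_j-O(a)$, so $J^\flat\subseteq J_1$. Thus $J\cap J^\flat$ is obtained from $J^\flat$ by removing $z\leq a$ cells of dimension $0$. It is generated in degrees at most $s_j$, hence equals $\In(K)$. So $K$ is $s_j$-regular, and $z$ is constant on each layer.

A general hyperplane section of the scheme defined by $K^+$ has initial ideal generated by $G(J^\flat)$, so its coordinate ring has depth at least $2$. Hence $x_0$ acts surjectively on $H^1_*(\widetilde{K^+})$. This module vanishes in very negative degrees, because the scheme has no closed associated points, so it is zero. Thus no generator of $\In(K^+)$ involves $x_1$, and $\In(K^+)=J^\flat$. It follows that $\In(I^+)=J_{j+1}$, that $I^+/K^+=S_HF$, and that the sheaf $\Theta$ of $K^+/K$ has length $z$.

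From now on we work with sheaves. Along a smooth curve in a layer, $K$ varies flatly, being generated by $I_{s_j}$. So do $K^+$ and $I^+$: their flat limits have the right Hilbert polynomials and contain $K$ and $I$ with quotients of dimension at most $j$. Hence $H$, $\zz$, $F$ and $\Theta$ also vary in flat families.

Assume that $x_0$ is invertible on $\Theta$ and that $x_0,\dots,x_{j+1}$ are coordinates on $H$. Let $\mathfrak a$ be generated by the homogenized characteristic polynomials of $x_1/x_0,\dots,x_{j+1}/x_0$ on $\Theta$. The subsheaf $\mathfrak aF$ of $I^+/K$ is killed by $I_H$ and is isomorphic to $\mathfrak a\OO_H(-r_{j+1})$.

Let $D=r_j$ refer to $p$. An ideal $I'$ with polynomial $p'$ is given by $K$ and an injection $\iota'\colon\zz(1-D)\to I^+/K$. For $G\in(\mathfrak aF)_D$, put
\[
\iota=x_0\iota'+G\colon\zz(-D)\longrightarrow I^+/K.
\]
If $\iota$ is injective, it defines an ideal with polynomial $p$. Its layer depends only on that of $I'$, because $K$ is $s_j$-regular. So each component of a layer for $p'$ gives an irreducible subset of a layer for $p$.

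These subsets contain every ideal in generic coordinates. Indeed, $\mathfrak aF\subseteq\mathcal Hom(\zz,I^+/K)$ has a quotient of finite length on which $x_0$ is invertible, and $H^1(\mathfrak a\OO_H(a_j-1))=0$. So every $\iota$ can be written as $x_0\iota'+G$. Adding a general section of $\mathfrak aF$ to $\iota'$ makes it injective.
\end{proof}

\begin{theorem}\label{thm:upper}
For every $p(t)$, we have $\log N(p)\lesssim a^{2-2/n}\log(a+1)$.
\end{theorem}

\begin{proof}
We bound $N^*(p)$. By Lemma \ref{lem:stable} we may assume $r\lesssim a$. By Lemma \ref{lem:gens} there are $(a+1)^{O(a^{1-1/n})}$ ideals $J$. So we fix $J$ and count the components $W$ of layers whose general member has initial ideal $J$. Note that $a^{3/2}\leq a^{2-2/n}$.

\emph{Case 1: $\kappa=1$, or the main $1$-column is not long.} Each $W$ is dominated by a component of $\St_J$. By Proposition \ref{prop:tangent} and Lemma \ref{lem:moves}, that component has codimension $O(a^{2-2/n})$ in the affine space of Lemma \ref{lem:stratum}. We conclude by B\'ezout's theorem.

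\emph{Case 2: $\kappa\geq2$ and the main $1$-column is long.} Apply Lemma \ref{lem:structure} with $j=1$, and mark the invariants of $J'=\In(K)$ with primes. The ideal $\zz$ defines a finite subscheme $Z$ of the plane $H$. Comparing Hilbert polynomials shows that $J^\flat/J'$ has constant Hilbert polynomial, equal to the number of $0$-cells of $J$ minus $\deg Z$. So $\deg Z\leq a$ and $J'_1=J^\flat$.

Thus $J'$ has at most $a$ cells of dimension $0$. Its other cells are those of $J$, with the main $1$-column replaced by the $2$-cell $u$. Put $\theta=r_2-|u|\lesssim\sqrt a$. The $1$-terms of $J'$ are the $1$-terms of $J$ outside the main column, together with $[1,s]$ for $|u|\leq s<r_2$. Therefore
\[
0<\sigma_2'=\sigma_2+\theta\lesssim\sqrt a,\qquad a_2'\leq3\sigma_2',\qquad a_1'=E_1+\theta\lesssim\sqrt a.
\]
Lemma \ref{lem:num}(ii) gives $\sigma'_1\leq\sigma_1+O(a)$, so $a'\lesssim a$. With $k=\max(3,\kappa)$, Proposition \ref{prop:tangent} yields
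\[
T(J')\leq\Phi_k(J)+O(a^{2-2/n}).
\]

The triple $(K,H,Z)$ lies in a product $\mathcal B$ of $\St_{J'}$, an affine chart of the Grassmannian of planes, and one of at most $2^a$ Gr\"obner strata of points in the plane. So $\mathcal B$ is closed in an affine space of dimension $T(J')+O(a)$. The ideal $I$ is given by an injective element of
\[
\Hom\bigl(\mathcal I_{Z/H}(-D),\widetilde{S/K}\bigr).
\]
By regularity, this space is computed by linear algebra in two consecutive degrees of size $O(a)$. So the loci where its dimension is at least $h$ are defined by minors of degree $(a+1)^{O(1)}$.

Let $\mathcal B'$ be a component of a locus where the dimension is exactly $h$. The injective homomorphisms over $\mathcal B'$ give an irreducible family in $\Hilb{p(t)}$. It lies in one layer, because every large $j$ satisfies $j\geq3$ and $s_j<D$. Hence each $W$ is the closure, in its layer, of such a family. Since $I^{(k)}=K^{(k)}$, Lemma \ref{lem:moves} gives $\dim\mathcal B'\geq\Phi_k(J)-O(a)$. So $\mathcal B'$ has codimension $O(a^{2-2/n})$ in the affine space, and B\'ezout's theorem applies again.
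\end{proof}

\section{Rigid matrices and modules}\label{sec:rigid}

In this section $S=\kk[x_1,\dots,x_n]$ and $\mm=(x_1,\dots,x_n)$. We let $R=\kk'[[\varpi]]$, where $\kk'$ is any extension field of $\kk$. A \emph{deformation} of an $S$-module $N$ is a finitely generated $R\otimes S$-module, flat over $R$, with special fibre $\kk'\otimes N$. The integer $m$ is large, and \emph{fixed} means independent of $m$.

\begin{lemma}\label{lem:matrices}
There is a fixed finite system of noncommutative polynomial equations over $\ZZ$ with $2^{m^2}$ pairwise nonconjugate solutions in $m\times m$ matrices over $\kk$, each of which is rigid: every solution over $R$ that reduces to it is conjugate to it.
\end{lemma}

\begin{proof}
Indices run from $0$ to $m-1$. Let $U=\diag(i)$, let $P$ be the shift $e_i\mapsto e_{i+1}$, and let $P^*$ be its transpose. They satisfy
\[
[U,P]=P,\qquad[U,P^*]=-P^*,\qquad UPP^*=U.
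\]
This solution is rigid. Indeed, over $R$ the matrix $U$ has an eigenbasis $e_i=P^ie_0$ with eigenvalues $\lambda+i$. Then $Pe_{m-1}=P^*e_0=0$ and $P^*e_i=c_ie_{i-1}$, and the last equation gives $\lambda=0$ and $c_i=1$.

Put $E=1-PP^*$. For a diagonal matrix $\Delta$, the equations
\[
X=E+P\Delta XP^*\qquad\text{and}\qquad X=\Delta(1-P^*P)+P^*XP
\]
have the unique solutions $\diag(\Delta_0\cdots\Delta_{i-1})$ and the scalar $\Delta_{m-1}$. Using these, and adjoining inverses, we successively pin down
\[
D=\diag(2^i),\quad\Theta=\diag(2^{i^2}),\quad 2^m,\quad2^{m^2},\quad\Xi=\diag(2^{-2mi}),\quad\Theta'=\diag(2^{(i+m)^2}).
\]
The equations $V=E+PV$ and $G=V+D^{-2}GP^*$ pin down $G=(2^{-2ij})$.

Put $\beta(X,Y)=X\Theta Y+\Xi X\Theta'Y\Xi$. Add unknowns $X,Y$ and the equations
\[
\beta(X,Y)=0,\qquad\beta(G-X,G-Y)=0.
\]
Write $X_{ij}=2^{-2ij}x_{ij}$ and $Y_{jk}=2^{-2jk}y_{jk}$, and read the subscripts of $x,y$ modulo $m$. The equations become
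\[
\sum_{j=0}^{2m-1}2^{(j-i-k)^2}x_{ij}y_{jk}=0,\qquad\sum_{j=0}^{2m-1}2^{(j-i-k)^2}(1-x_{ij})(1-y_{jk})=0\qquad(0\leq i,k<m).
\]
Modulo $2$, they split into $m^2$ systems $xy=(1-x)(1-y)=0$ in the disjoint pairs of variables $(x_{i,i+k},y_{i+k,k})$. Each has two nondegenerate solutions. Hensel's lemma gives $2^{m^2}$ nondegenerate solutions over $\ZZ_2$, hence as many isolated solutions over $\kk$.
\end{proof}

We index these solutions by $\lambda$. Two matrices made of $m\times m$ blocks are \emph{equivalent} if they differ by invertible block diagonal matrices on the left and on the right.

\begin{lemma}\label{lem:pattern}
There are a fixed $k$, a fixed block format, and a fixed set $\mathcal Z$ of block positions with the following property. There are matrices $A_\lambda$ of rank $km$ that vanish on $\mathcal Z$ and are pairwise inequivalent over every extension field. Every matrix over $R$ of rank $km$ that vanishes on $\mathcal Z$ and reduces to $A_\lambda$ is equivalent to $A_\lambda$.
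\end{lemma}

\begin{proof}
After adding unknowns, we may assume that they are $X_0=1,X_1,\dots,X_{k-1}$. We may also assume that each equation is $X_a=X_b$, $X_c=X_a+X_b$ or $X_c=X_aX_b$, with $0,a,b,c$ distinct in the last two cases. Let $\epsilon_i$ and $\epsilon_i^*$ be the coordinate block columns and block rows of length $k$. Consider the following columns and rows.
\[
\begin{array}{l|l|l}
&\text{columns}&\text{rows}\\\hline
\text{always}&\epsilon_i,\ \ \sum\epsilon_i,\ \ \xi=\sum\epsilon_iX_i&\epsilon_i^*,\ \ \epsilon_i^*-\epsilon_j^*\\
X_c=X_a+X_b&\epsilon_a+\epsilon_c,\ \ \epsilon_b+\epsilon_c&\epsilon_a^*+\epsilon_b^*-\epsilon_c^*\\
X_c=X_aX_b&\epsilon_0+\epsilon_b+(\epsilon_a+\epsilon_c)X_a&X_a\epsilon_0^*-\epsilon_a^*,\ \ X_a\epsilon_b^*-\epsilon_c^*
\end{array}
\]
Let $A_\lambda$ be the matrix of all products of a row and a column. Let $\mathcal Z$ consist of the products that vanish identically or by one of the equations.

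A lift of $A_\lambda$ as in the statement is again a matrix of products of rows and columns of length $k$, since its coordinate submatrix is invertible. Up to equivalence, the $\epsilon_i$, the $\epsilon_i^*$ and $\sum\epsilon_i$ are unchanged, and every other row and column keeps one of its entries $\pm1$. The zeros in $\mathcal Z$ then force, in turn, the supports of all rows and columns, the rows $\epsilon_i^*-\epsilon_j^*$, and the shapes in the table, with the $X_i$ read from $\xi$. They also force the $X_i$ to solve the system. This reconstruction is unique up to conjugation, so Lemma \ref{lem:matrices} gives both claims.
\end{proof}

A family of graded modules $(N_\lambda)$ has \emph{overlap at most $\mu$} if no graded module over an extension field of $\kk$ arises, by extension of scalars, from the generic fibres of graded deformations of more than $\mu$ of the $N_\lambda$.

\begin{proposition}\label{prop:B}
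There is a family $(B_\lambda)$ of graded modules of finite length, with overlap $2^{O(m)}$, whose Hilbert functions are all $m$ times a fixed function.
\end{proposition}

\begin{proof}
By restriction of scalars we may assume $n=4$. Choose distinct points $p_H\in\PP^3$, one for each block row $H$, and a fixed $\delta\gg0$. For each block column $G$, choose general forms $f_G,g_G$ of degree $\delta$ through the $p_H$ with $(H,G)\notin\mathcal Z$. They define a smooth connected curve that avoids the other $p_H$. Put $P_G=S/(f_G,g_G)$.

For $G\neq G'$ we have $\Hom(P_G,P_{G'})_0=\Ext^1(P_G,P_{G'})_0=0$. For the second equality, suppose that $g_Gu=f_Gv$ in $P_{G'}$, with $u,v$ of degree $\delta$. Then $u$ vanishes on the reduced complete intersection $V(f_G,f_{G'},g_{G'})$, except possibly at the $p_H$. By the Cayley--Bacharach theorem \cite{EGH}, it vanishes there too. So $(u,v)$ is a scalar multiple of $(f_G,g_G)$ in $P_{G'}$.

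Put $c=2\delta+1$. On the curve of $G$, choose $\dim(P_G)_c-1$ general points, called \emph{private} to $G$. Up to a scalar, exactly one $s_G\in(P_G)_c$ vanishes at all of them, and it is nonzero at the $p_H$ on the curve. We may assume that all our points $p$ have $x_1=1$. Let $T_p=\kk[x_1]$ be the coordinate ring of $p$. Define
\[
\theta\colon P=\bigoplus_GP_G^m\longrightarrow T=\bigoplus_pT_p^m
\]
to be evaluation times a matrix. That matrix is $(A_\lambda)_{HG}/s_G(p_H)$ at the points $p_H$ on the curve of $G$, the identity at the points private to $G$, and zero elsewhere. Let $B_\lambda$ be $P$ in degrees less than $c$, $\theta(P_c)$ in degree $c$, $T$ in degrees $c+1,c+2,c+3$, and zero above.

Let $B'$ be a graded deformation of $B_\lambda$. Its generators of degree $0$ and relations of degree $\delta$ present a module $P'$. This is a deformation of $P$, because the syzygies of $P$ have degree $2\delta<c$. The commuting operators $x_i/x_1$ on $B'_{c+1}$ define a deformation $T'$ of $T$. We obtain a map $\theta'\colon P'\to T'$ lifting $\theta$, which factors through $B'_c$ in degree $c$.

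By the vanishing of $\Ext^1$ we have $P'=\bigoplus P'_G$, and by Hensel's lemma $T'=\bigoplus T'_p$. By Nakayama's lemma, $\theta'$ maps $P'_G$ to zero in $T'_p$ unless $p$ lies on the curve of $G$. The kernel of the map from $(P'_G)_c$ to the private summands is free of rank $m$. The maps from these kernels to the $(T'_{p_H})_c$ form a matrix that lifts $A_\lambda$, vanishes on $\mathcal Z$, and has rank $km$. By Lemma \ref{lem:pattern}, its generic fibre determines $\lambda$.

The generic fibre of $B'$ determines those of $P'$, $T'$ and $\theta'$. The two decompositions are given by central idempotents of algebras that act faithfully on spaces of dimension $O(m)$. So there are $2^{O(m)}$ choices for them.
\end{proof}

Each constant vector field $\partial$ defines a class in $\Ext^1(N,N)_{-1}$, natural in the graded module $N$. We call it a \emph{translation}.

\begin{proposition}\label{prop:L}
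There are graded modules $L_\lambda$, generated in degree $0$ and not cyclic, such that:
\begin{enumerate}[(i)]
\item $\Ext^1(L_\lambda,L_\lambda)_{<0}$ consists of translations;
\item the family $(L_\lambda)$ has overlap $2^{O(m)}$;
\item up to a twist, $L_\lambda\cong I_\lambda/(F_1,\dots,F_{n-1})$, where the $F_i$ form a regular sequence and the ideal $I_\lambda$ has colength $d\lesssim m^{n/(n-1)}$, independent of $\lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
We drop $\lambda$ from the notation. The module $L$ will be the kernel of a map from a sum $\widehat L$ of coordinate rings of curves onto a module $Q$ of finite length that remembers $B$.

\smallskip
\emph{Step 1: the module $Q$.} Let $M$ be the second syzygy module in the Koszul resolution $S\otimes\bigwedge^\bullet S_1\otimes B$ of $B$. It is torsion-free of positive rank and has depth at least $2$. Since $n\geq4$,
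\begin{equation}\label{eq:M}
\Ext^{n-2}(M,S)=\Ext^n(B,S),\qquad\Ext^{n-3}(M,S)=\Ext^{n-1}(M,S)=0.
\end{equation}
Choose a fixed $s$ such that the first three terms of the resolution of $M$ are generated in degrees at most $s$. Then choose a fixed $e>s+n$ such that $\dim M_{s+e}>8n\dim M_s$ and
\begin{equation}\label{eq:direct}
f_1M_s+\dots+f_{4n}M_s\ \text{ is a direct sum for general }f_i\in S_e.
\end{equation}
This is possible because $M$ lies in a free module; one tests \eqref{eq:direct} on widely spaced monomials.

Put $Q_0=M_{s+e}^*$. Let $\mathcal R$ be the kernel of $S_e\otimes Q_0\to M_s^*$, and let $Q=(S\otimes Q_0)/(\mathcal R)$. Then $Q_j=S_j\otimes Q_0$ for $j<e$. Also $Q_{e+j}^*=\Hom(\mm^j,M)_{s-j}=M_{s-j}$ for $j\geq0$, by the depth condition. In particular $Q$ vanishes above degree $e+s$. For $V\subseteq S_e$, let $V^\perp=(VM_s)^\perp$ be the subspace of $Q_0$ killed by $V$.

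Let $\mathcal F$ consist of a general basis of $S_e$ and the sums of two of its elements. Then
\begin{equation}\label{eq:span}
\mathcal R=\sum_{f\in\mathcal F}f\otimes f^\perp.
\end{equation}
Indeed, by \eqref{eq:direct}, a linear map $S_e\to M_{s+e}$ that sends each $f\in\mathcal F$ into $fM_s$ is multiplication by one element of $M_s$.

\smallskip
\emph{Step 2: a grid of curves.} Let $\nu$ be an odd integer close to a large fixed multiple of $m^{1/(n-1)}$. For $a\in\ZZ/\nu$, let $\Pi_a$ be a pencil spanned by two elements of $\mathcal F$, using all pairs about equally often. Choose general members $f_{1,(a,k)}\in\Pi_a$ for $k=0,1,2$. For $2\leq i\leq n-1$, choose general pencils $\Pi_{i,1},\Pi_{i,2}\subset S_e$, and general members $f_{i,(b,l)}\in\Pi_{i,l}$ for $b\in\ZZ/\nu$. Any collection of these forms with at most two for each $i$ is a general tuple.

For a multi-index $\gamma=(\gamma_1,\dots,\gamma_{n-1})$ put $I_\gamma=(f_{1,\gamma_1},\dots,f_{n-1,\gamma_{n-1}})$, and let $\widehat L=\bigoplus_\gamma S/I_\gamma$. The \emph{$i$-line} through $\gamma$ consists of the indices that agree with $\gamma$ outside position $i$. We claim that
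\begin{equation}\label{eq:lines}
\varphi(f_{i,\gamma_i})=0\quad\text{for }\varphi\in\Hom(I_\gamma,S/I_{\gamma'})_{<0},\text{ unless $\gamma'$ is on the $i$-line through $\gamma$.}
\end{equation}
Suppose that $\gamma_k\neq\gamma'_k$ with $k\neq i$. Then $f_{k,\gamma_k}$ kills $\varphi(f_{i,\gamma_i})$ modulo $I_{\gamma'}+(f_{i,\gamma_i})$. If $\gamma_i=\gamma_i'$, then $f_{k,\gamma_k}$ is a nonzerodivisor on this quotient. Otherwise the quotient is a general Artinian complete intersection. By the strong Lefschetz property \cite{St}, a general form of degree $e$ acts injectively in degree $j$ when $2j+e\leq n(e-1)$. As $n\geq4$, this covers all $j<e$, and \eqref{eq:lines} follows.

The Koszul resolution of $S/I_\gamma$ also gives
\begin{equation}\label{eq:depth}
\Ext^q(\kk,\widehat L)_j=0\qquad\text{for }q\leq2\text{ and }j\leq e+s,
\end{equation}
because $e+s<(n-2)e-n$.

\smallskip
\emph{Step 3: the map $\widehat L\to Q$.} Write $\gamma=((a,k),y)$ with $y=(b,l)\in(\ZZ/\nu)^{n-2}\times\{1,2\}^{n-2}$. Give $\gamma$ the \emph{colour} $c=(a,b+h_{a,k},l)$, where
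\[
h_{a,0}=0,\qquad h_{a,1}=(1,a,0,\dots,0),\qquad h_{a,2}=(3,2a,0,\dots,0).
\]
Each colour occurs three times, and the colours on any line are distinct. The differences $h_{a,k}-h_{a,k'}$ with $k\neq k'$ are all distinct, so two $1$-lines share at most one colour.

Put $V_c=\Pi_a+\sum_i\Pi_{i,l_i}$. Choose a general $q_c\in V_c^\perp$, and write $q_\gamma=q_c$. The spaces $V_c^\perp$ have codimension less than $\frac14\dim Q_0$, so any $9\nu$ of the $q_c$ are independent. By the choice of $\nu$, each type $(\Pi_a,l)$ occurs for more than $\dim Q_0$ colours. By \eqref{eq:direct}, for $f\in\mathcal F$ the spaces $V_c^\perp$ with $f\in\Pi_a$ span $f^\perp$.

Sending the generator of $S/I_\gamma$ to $q_\gamma$ therefore defines a surjection $\pi\colon\widehat L\to Q$. By \eqref{eq:span}, the tensors $f_{i,\gamma_i}\otimes q_\gamma$ span $\mathcal R$. Hence $L=\ker\pi$ is generated in degree $0$. It is not cyclic.

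\smallskip
\emph{Step 4: proof of (i).} Let $\eta\in\Ext^1(L,L)_{-j}$ with $j>0$, and let $\iota\colon L\to\widehat L$ be the inclusion. By \eqref{eq:depth}, $\Ext^2(Q,\widehat L)_{-j}=0$. So $\iota\eta=\epsilon\iota$ for some $\epsilon\in\Ext^1(\widehat L,\widehat L)_{-j}$, and then $\pi\epsilon=\psi\pi$ for some $\psi\in\Ext^1(Q,Q)_{-j}$. Since $\Hom(L,Q)_{-j}=0$, it suffices to show that $\epsilon$ is a translation.

The class $\epsilon$ consists of homomorphisms $\epsilon_{\gamma\gamma'}\colon I_\gamma\to S/I_{\gamma'}$, and $\psi$ is a homomorphism $(\mathcal R)\to Q$. By \eqref{eq:lines},
\begin{equation}\label{eq:psi}
\psi(f_{i,\gamma_i}\otimes q_\gamma)=\sum_{\gamma'\text{ on the $i$-line through }\gamma}\epsilon_{\gamma\gamma'}(f_{i,\gamma_i})\otimes q_{\gamma'}\qquad\text{in }S_{e-j}\otimes Q_0.
\end{equation}
Apply this with $i=1$ to the three indices of a colour $c$. Their three forms satisfy a linear relation with nonzero coefficients, and their three lines pairwise share only the colour $c$. By independence, $\psi(f\otimes q_c)\in S_{e-j}\otimes q_c$ for all $f\in\Pi_a$.

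The $q_c$ of one type are more than $\dim V_c^\perp$ general vectors of $V_c^\perp$. Hence $\psi(f\otimes q)=g\otimes q$ on $V_c^\perp$, with $g$ independent of $q$. Any two spaces $V_c^\perp$ meet nontrivially. So for $f\in\mathcal F$ we get $\psi(f\otimes q)=g_f\otimes q$ on $f^\perp$. Evaluating on a common vector $q$ shows that $g_{f+f'}=g_f+g_{f'}$ for basis elements $f,f'$. By \eqref{eq:span}, $\psi=\psi_0\otimes1$ on $\mathcal R$ for a linear map $\psi_0\colon S_e\to S_{e-j}$.

For linear forms $x,y$ and $u\in S_{e-1}$, the form $h=y\psi_0(xu)-x\psi_0(yu)$ kills $\langle xu,yu\rangle^\perp$. If $j\geq2$, this gives $h=0$, so $\psi_0\in\Hom(\mm^e,S)_{-j}=0$.

If $j=1$, it gives $hM_s\subseteq uM$. As $M_s$ generates a sheaf with full support, $h$ vanishes wherever $u$ does. Hence $\psi_0(xu)$ vanishes at every point of $\PP^{n-1}$ where $x$ and $u$ vanish. Such products span the forms singular at that point. So $\psi_0\colon S_e\otimes\OO\to\OO(e-1)$ factors through the surjective gradient map $S_e\otimes\OO\to\OO(e-1)^n$. Thus $\psi_0$ is a constant vector field.

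After subtracting a translation we have $\psi=0$. The vectors on a line are independent, so \eqref{eq:psi} gives $\epsilon=0$.

\smallskip
\emph{Step 5: proof of (ii).} Let $L'$ be a graded deformation of $L$. Put $\widehat L'_j=L'_j$ for $j>e+s$. For $j=e+s,\dots,0$, let $\widehat L'_j$ be the kernel of the Koszul map
\[
(\widehat L'_{j+1})^n\longrightarrow(\widehat L'_{j+2})^{\binom n2}.
\]
By \eqref{eq:depth}, this map has constant rank and its kernel reduces to $\widehat L_j$. So $\widehat L'$ is a deformation of $\widehat L$, and $\widehat L'/L'$ is a deformation of $Q$.

The dual of the part of $\widehat L'/L'$ of degree at least $e$ is a deformation of $M/M_{>s}$. Its generators and relations of degree at most $s$ present a deformation $M'$ of $M$, by the choice of $s$. By \eqref{eq:M}, $\Ext^{n-2}(M',R\otimes S)$ is a deformation of the dual of $B$, up to a twist. All these operations commute with passing to the generic fibre and with field extensions. Now apply Proposition \ref{prop:B}.

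\smallskip
\emph{Step 6: proof of (iii).} Let $F_i$ be the product of all the forms $f_{i,\ast}$. Send the generator of $S/I_\gamma$ to $\prod_iF_i/f_{i,\gamma_i}$, which has degree $\Delta=O(\nu)$. This gives a map $\widehat L(-\Delta)\to S/(F_1,\dots,F_{n-1})$. It is an isomorphism away from the origin, hence injective. In degrees at least $ne$, the Hilbert function of $L$ equals $\prod_i\deg F_i$, which bounds that of $S/(F_1,\dots,F_{n-1})$. So the image of $L$ contains everything of degree at least $\Delta+ne$, and its colength is $O(\nu^n)$.
\end{proof}

The last lemma is the analogue for modules of the criterion of trivial negative tangents \cite{Je1}.

\begin{lemma}\label{lem:flat}
Let $L$ be generated in degree $0$, and suppose that $\Ext^1(L,L)_{<0}$ consists of translations. For every deformation $L'$ of $L$ there is a point $x\in R^n$ such that the associated graded module of $L'$ at $x$ is a graded deformation of $L$.
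\end{lemma}

\begin{proof}
Lift the differential $\mathsf d_0$ of the minimal graded resolution of $L$, order by order, to a resolution of $L'/\varpi^jL'$. Suppose that the lift has no terms of negative degree modulo $\varpi^j$. Let $\varpi^j\eta$ be its negative part modulo $\varpi^{j+1}$. Then $\mathsf d_0\eta+\eta\mathsf d_0=0$. By hypothesis, $\eta$ can be removed by a change of basis and a translation, both trivial modulo $\varpi^j$.

These translations converge to a point $x$. Modulo each $\varpi^j$, the resolution is filtered at $x$. Its associated graded complex lifts the resolution of $L$, so it resolves a flat module. That module is the associated graded module of $L'/\varpi^jL'$. Hence $L'/\mm_x^iL'$ is free over $R$ for every $i$.
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{The lower bound}

\begin{theorem}\label{thm:lower}
There are $c,C>0$, depending only on $n$, such that $\log N(p)\geq c\,a^{2-2/n}-C$ for every $p(t)$.
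\end{theorem}

\begin{proof}
Take $d$ and the ideals $I_\lambda$ from Proposition \ref{prop:L}. Let $W$ be a component of the Hilbert scheme of $d$ points of $\mathbb A^n$. Let $\mathcal Y\to W$ be the vector bundle of $(n-1)$-tuples of elements of the ideal, of degree at most a large bound. The geometric generic point of $\mathcal Y$ gives an ideal $I$ and a module $\mathcal L=I/(F_1,\dots,F_{n-1})$.

Suppose that $I_\lambda\in W$. Choose a discrete valuation ring of the function field of $\mathcal Y$ centred at the point given by Proposition \ref{prop:L}(iii), and complete it. Since regular sequences deform flatly, we obtain a deformation of $L_\lambda$ whose generic fibre agrees with $\mathcal L$ over a common extension field.

By Lemma \ref{lem:flat}, the associated graded module of $\mathcal L$ at some point $x$ is the generic fibre of a graded deformation of $L_\lambda$. As $\mathcal L$ is not cyclic at $x$, this is one of the at most $d$ points of $V(I)$. So $W$ contains $I_\lambda$ for at most $d\,2^{O(m)}$ indices $\lambda$. Hence $N(d)\geq2^{m^2-O(m)}$.

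Now choose $m\gtrsim a^{1-1/n}$ with $d\leq a$, and fix a component $W_0$ of $\Hilb{p(t)-d}$. The map sending two disjoint subschemes to their union is \'etale. So $W_0\times W$ gives a component of $\Hilb{p(t)}$. Its general member has at most $a$ isolated points, so it arises from at most $2^a$ components $W$. Thus $N(p)\geq2^{m^2-O(m)-a}$.
\end{proof}

\subsection{Punctual Hilbert schemes}

To remove the logarithm we need equations that are mostly quadratic. We obtain them from the Abel map \cite{AK} and the description of Ulrich sheaves by linear matrices \cite{ES}.

\begin{theorem}\label{thm:points}
For large $d$, we have $d^{2-2/n}\lesssim\log N(d)\lesssim d^{2-2/n}$. The upper bound also holds for $n=3$.
\end{theorem}

\begin{proof}
The lower bound is Theorem \ref{thm:lower}. Let $W$ be a component of the Hilbert scheme of $d$ points of $\mathbb A^n$. Choose a monomial ideal $J\in W$ whose standard monomials have the least possible sum of degrees.

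Let $x,y$ be two variables. Apply $x\mapsto x+y^2$ and take the initial ideal for the total degree. The result is still in $W$. For a monomial $w$ in the other variables, identify the span of the $wx^iy^{c-2i}$ with a space of polynomials in $X=x/y^2$. Any $k$ distinct powers of $X+1$ span a space whose orders of vanishing at $0$ are $0,\dots,k-1$. So the new ideal is monomial, and in each such span its standard monomials are those of lowest degree. By minimality, the same holds for $J$.

Thus a standard monomial stays standard when a factor $y^2$ is replaced by $x$. If one has degree $\delta$, then all monomials of degree at most $\delta/2n$ are standard, so $\delta\lesssim d^{1/n}$. Hence there is $e\lesssim d^{1/n}$ such that the general member $Z\subset\PP^n$ of every component has an $(e-1)$-regular ideal sheaf.

By Bertini's theorem, general forms $f=(f_1,\dots,f_{n-1})$ of degree $e$ through $Z$ define an integral curve $C$ of degree $\rho=e^{n-1}$, disjoint from $V(x_0,x_1)$. Put $k=ne$. Then $H^1(\mathcal I_{Z/C}(k))=0$. Adding general points of $C$ gives a scheme $Z^+$ such that $\mathcal I_{Z^+/C}(k)$ has no cohomology.

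Let $\mathcal U$ be the variety of all pairs $(f,Z^+)$ with $C$ integral and disjoint from $V(x_0,x_1)$, and with $\mathcal I_{Z^+/C}(k)$ nonzero and without cohomology. The forms $f$ range over a vector bundle, and the added points are smooth on $C$. So each $W$ gives a component of $\mathcal U$. Different $W$ give different components, because $Z^+$ determines $Z$ up to moving reduced isolated points.

For a point of $\mathcal U$, the sheaf $\mathcal F=\mathcal I_{Z^+/C}(k)$ pushes forward to $\OO_{\PP^1}(-1)^\rho$. So $x_2,\dots,x_n$ act on its module of sections by $\rho\times\rho$ matrices $X_i$ of linear forms in $x_0,x_1$. Let $\mathbf e$ be the first basis vector, and let $\mathcal P$ be the variety of tuples $(f,X_2,\dots,X_n)$ with
\[
[X_i,X_j]=0,\qquad f_l(x_0,x_1,X_2,\dots,X_n)\,\mathbf e=0.
\]
It is defined by $O(\rho^2)$ quadrics and $O(\rho e)$ equations of degree $e+1$. So it has $2^{O(\rho^2)}$ components.

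Consider the open subset of $\mathcal P$ where $C$ is integral and disjoint from $V(x_0,x_1)$, and where $\mathbf e$ is a cyclic vector over $\kk(x_0,x_1)$. There the matrices define a torsion-free sheaf $\mathcal F$ of rank one on $C$, without cohomology. The space $\Hom(\mathcal F,\OO_C(k))$ is dual to $H^1(\mathcal F\otimes\omega_C(-k))$, and the corresponding $H^0$ vanishes. These spaces therefore form a vector bundle. Its nonzero vectors map onto $\mathcal U$. Hence $\log N(d)\lesssim\rho^2\lesssim d^{2-2/n}$.
\end{proof}

\begin{corollary}\label{cor:borel}
The scheme $\Hilb{d}$ has $\exp(O(d^{1-1/n}\log d))$ Borel-fixed points. For large $d$, one of them lies on at least $\exp(c\,d^{2-2/n})$ irreducible components, with $c>0$ depending only on $n$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:gens}, a saturated strongly stable ideal of $d$ points has $O(d^{1-1/n})$ generators, of degree at most $d$. Every component contains a Borel-fixed point. Now apply Theorem \ref{thm:points}.
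\end{proof}

\begin{thebibliography}{99}
\bibitem{AK} A.~Altman and S.~Kleiman, \emph{Compactifying the Picard scheme}, Adv. Math. \textbf{35} (1980).
\bibitem{BCR} C.~Bertone, F.~Cioffi and M.~Roggero, \emph{Double-generic initial ideal and Hilbert scheme}, Ann. Mat. Pura Appl. \textbf{196} (2017).
\bibitem{BI} J.~Brian\c{c}on and A.~Iarrobino, \emph{Dimension of the punctual Hilbert scheme}, J. Algebra \textbf{55} (1978).
\bibitem{Ei} D.~Eisenbud, \emph{Commutative algebra with a view toward algebraic geometry}, Springer, 1995.
\bibitem{EGH} D.~Eisenbud, M.~Green and J.~Harris, \emph{Cayley--Bacharach theorems and conjectures}, Bull. Amer. Math. Soc. \textbf{33} (1996).
\bibitem{ES} D.~Eisenbud and F.-O.~Schreyer, \emph{Resultants and Chow forms via exterior syzygies}, J. Amer. Math. Soc. \textbf{16} (2003).
\bibitem{EK} S.~Eliahou and M.~Kervaire, \emph{Minimal resolutions of some monomial ideals}, J. Algebra \textbf{129} (1990).
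\bibitem{EHM} Ph.~Ellia, A.~Hirschowitz and E.~Mezzetti, \emph{On the number of irreducible components of the Hilbert scheme of smooth space curves}, Internat. J. Math. \textbf{3} (1992).
\bibitem{Fu} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem{Go} G.~Gotzmann, \emph{Eine Bedingung f\"ur die Flachheit und das Hilbertpolynom eines graduierten Ringes}, Math. Z. \textbf{158} (1978).
\bibitem{Gr} M.~Green, \emph{Generic initial ideals}, in: Six lectures on commutative algebra, Birkh\"auser, 1998.
\bibitem{Ha} R.~Hartshorne, \emph{Connectedness of the Hilbert scheme}, Publ. Math. IH\'ES \textbf{29} (1966).
\bibitem{Ia1} A.~Iarrobino, \emph{Reducibility of the families of $0$-dimensional schemes on a variety}, Invent. Math. \textbf{15} (1972).
\bibitem{Ia2} A.~Iarrobino, \emph{The number of generic singularities}, Rice Univ. Studies \textbf{59} (1973).
\bibitem{IE} A.~Iarrobino and J.~Emsalem, \emph{Some zero-dimensional generic singularities; finite algebras having small tangent space}, Compositio Math. \textbf{36} (1978).
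\bibitem{Je1} J.~Jelisiejew, \emph{Elementary components of Hilbert schemes of points}, J. Lond. Math. Soc. \textbf{100} (2019).
\bibitem{Je2} J.~Jelisiejew, \emph{Pathologies on the Hilbert scheme of points}, Invent. Math. \textbf{220} (2020).
\bibitem{Je3} J.~Jelisiejew, \emph{Open problems in deformations of Artinian algebras, Hilbert schemes and around}, arXiv:2307.08777.
\bibitem{KL} Y.~Kambe and P.~Lella, \emph{The Gr\"obner fan of the Hilbert scheme}, arXiv:2002.08284.
\bibitem{Kw} H.~J.~Kweon, \emph{Bounds on the torsion subgroups of N\'eron--Severi groups}, arXiv:1902.02753.
\bibitem{LR} P.~Lella and M.~Roggero, \emph{Rational components of Hilbert schemes}, Rend. Semin. Mat. Univ. Padova \textbf{126} (2011).
\bibitem{Mn} N.~Mn\"ev, \emph{The universality theorems on the classification problem of configuration varieties and convex polytopes varieties}, Lecture Notes in Math. \textbf{1346}, Springer, 1988.
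\bibitem{Re} A.~Reeves, \emph{The radius of the Hilbert scheme}, J. Algebraic Geom. \textbf{4} (1995).
\bibitem{RS} A.~Reeves and M.~Stillman, \emph{Smoothness of the lexicographic point}, J. Algebraic Geom. \textbf{6} (1997).
\bibitem{Si} K.~\v{S}ivic, \emph{2-step ideals and commuting matrices}, arXiv:2609.24491.
\bibitem{SS} R.~Skjelnes and G.~G.~Smith, \emph{Smooth Hilbert schemes: their classification and geometry}, J. Reine Angew. Math. \textbf{794} (2023).
\bibitem{Sta} A.~Staal, \emph{The ubiquity of smooth Hilbert schemes}, Math. Z. \textbf{296} (2020).
\bibitem{St} R.~Stanley, \emph{Weyl groups, the hard Lefschetz theorem, and the Sperner property}, SIAM J. Algebraic Discrete Methods \textbf{1} (1980).
\bibitem{Va} R.~Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. \textbf{164} (2006).
\end{thebibliography}

\end{document}
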